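\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{{\bf E}\,}
\renewcommand{\P}{{\bf P}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\CR}{{\cal R}}
\newcommand{\CP}{{\cal P}}
\newcommand{\om}{\omega}
\newcommand{\vs}{\vskip 0.2cm}

\begin{document}
\title{On High Moments and Exceptional Eigenvalues\\ of Random Covers of Hyperbolic Surfaces with Cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a uniformly random cover $X_n$ of degree $n$ of a non-compact hyperbolic surface of finite area. Hide and Magee proved that $X_n$ has no new Laplace eigenvalues below $1/4-\varepsilon$ with probability tending to one. We study whether $\varepsilon$ can be removed with probability bounded away from zero, as it can for random regular graphs. Our main result is that it cannot: for any $J$ and $x$, with probability tending to one, $X_n$ has at least $J$ new eigenvalues below $1/4-xn^{-2/3}$. In particular, the bound $\lambda_1\ge1/4$, conjectured by Selberg for congruence subgroups, fails for almost every subgroup of large index in $\Gamma(2)$. The proof is based on the moments of sums over paths of length of order $n^{1/3}$ that join the cusps of $X_n$.
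\end{abstract}

{\it Running title:} Exceptional Eigenvalues of Random Covers

\section{Introduction}

The continuous spectrum of the Laplacian of a non-compact hyperbolic surface of finite area is $[1/4,\infty)$. Eigenvalues in $(0,1/4)$ are called exceptional. In 1965, A.~Selberg conjectured that the congruence covers of the modular surface have none \cite{Se}. He proved the bound $3/16$, later improved to $975/4096$ \cite{KS}. He also observed that exceptional eigenvalues do appear for certain non-congruence covers. They are now known to appear on surfaces with many cusps compared with the genus \cite{Z}, and on Weil--Petersson random surfaces of genus $g$ with much more than $\sqrt g$ cusps \cite{SW}.

A typical cover has a much better spectral gap than these examples. W.~Hide and M.~Magee proved that a random cover of large degree has, with high probability, no new eigenvalues below $1/4-\varepsilon$ \cite{HM}; see \cite{H} for a rate. Similar results hold for closed surfaces \cite{AM,HMT,MPH} and for Weil--Petersson surfaces with not many cusps \cite{HH}. We refer to \cite{MN} for a survey.

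These results leave open whether a typical cover has new exceptional eigenvalues. For regular graphs the corresponding question is settled. The second eigenvalue has Tracy--Widom fluctuations of order $n^{-2/3}$ around the spectral edge of the tree, and about $69\%$ of the graphs are Ramanujan \cite{HMY}. The same law around $1/4$ has been conjectured for suitable models of random surfaces \cite{HMT}, mainly with closed surfaces in view. If it held for the covers of \cite{HM}, then Selberg's bound would be true for a positive proportion of the subgroups of $\Gamma(2)$.

In the present work we show that this proportion tends to zero, and that the same happens over every base surface with a cusp. We use the method of high moments, in which the paths that contribute to a moment are classified by their self-intersections. It is due to Ya.~Sinai and A.~Soshnikov \cite{SS}, and was extended to dilute matrices on the scale $n^{-2/3}$ by O.~Khorunzhiy \cite{K}. There it bounds the spectral norm from above. Here it serves to produce eigenvalues beyond the spectral edge.

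Section 2 contains the main theorems and the moment estimates from which they follow. In Section 3, we define paths, trial functions and diagrams and state the basic lemmas. The theorems are deduced in Section 4. The lemmas are proved in Sections 5 and 6, and the estimate from below of the third moment in Section 7. Section 8 contains some comments.

\section{Main results}

Let $X=\Gamma\backslash\bH$ be a connected orientable non-compact hyperbolic surface of finite area. The group $\Gamma$ is free of rank at least two. Let $X_n$ be the cover of degree $n$ given by a uniformly random homomorphism $\Gamma\to S_n$. The eigenvalues of $X_n$ that remain after those of $X$ are removed, with multiplicity, are called {\it new}.

\vs
{\bf Theorem 2.1.} {\it For any integer $J$ and any $x>0$,}
$$
\lim_{n\to\infty}\P\left\{X_n \hbox{ has at least $J$ new eigenvalues below } \frac14-\frac{x}{n^{2/3}}\right\}=1.
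\eqno(2.1)
$$

{\bf Theorem 2.2.} {\it For any $J$, the proportion of the subgroups $\Gamma'\subset\Gamma$ of index $n$ such that $\Gamma'\backslash\bH$ has at least $J$ exceptional eigenvalues tends to $1$ as $n\to\infty$.}

\vs
{\it Remarks.}

1. By (2.1) and \cite{HM}, the $J$-th new eigenvalue $\lambda_J^{\rm new}$ exists with high probability and tends to $1/4$ from below, while $n^{2/3}(1/4-\lambda_J^{\rm new})\to\infty$ in probability. Thus there is no limit law centred at $1/4$ on the scale $n^{-2/3}$.

2. The theorems apply to $\Gamma=\Gamma(2)$. They do not contradict Selberg's conjecture, since congruence subgroups form a vanishing proportion.

\vs
Fix an ideal triangulation of $X$. Up to relabelling, $X_n$ is obtained by taking $n$ copies of each triangle and gluing them along each edge by an independent uniform permutation. Fix also one cusp of $X$. A cusp of $X_n$ above it is called a {\it ring} if no triangle has two corners there. We use the same word for the cycle of triangles around it. The {\it width} $b$ of the ring is its degree over the cusp of $X$.

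Given a large number $A$, we set
$$
\gamma=A^{-20},\quad R=(\gamma n)^{1/3},\quad k=R/A,\quad N=\lceil e^{2A}\rceil,\quad \lambda=\frac14-\frac1{k^2},
\eqno(2.2)
$$
and $Q(f,g)=\int_{X_n}(\nabla f\cdot\nabla g-\lambda fg)$.

Except in Subsection 4.3, we prescribe $N$ disjoint rings of widths $b_1,\dots,b_N\in[3,L]$ and condition on the gluings that form them. The word ring then refers to these rings only. Positive constants $C$ and $a$, and those implied by $\asymp$, depend only on $X$. The symbols $O$ and $o$ refer to $n\to\infty$ with $A$ and $L$ fixed, uniformly in the rings. We write $\|\cdot\|_2$ and $\|\cdot\|_4$ for Schatten norms. Our main technical result is as follows.

\vs
{\bf Theorem 2.3.} {\it Let $A\ge A_0(X)$ and $n\ge n_0(X,A,L)$. There exist random compactly supported Lipschitz functions $f_1,\dots,f_N$ on $X_n$, a random real $N\times N$ matrix $W$ and a number $\tau$ such that, with $Q=(Q(f_i,f_j))_{i,j}$,}
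$$
\E\|Q+W\|_2\le CA^2e^{-A}N/R,\qquad \E\|W\|_4^4\le C\gamma^3(N/R)^4,
\eqno(2.3)
$$
$$
\E(\Tr W^3-\tau)^2\le C\gamma^5(N/R)^6,\qquad \tau\ge aA^{-3}\gamma^2(N/R)^3.
\eqno(2.4)
$$

Theorem 2.3 is proved in Section 4. The function $f_i$ is a modified Eisenstein series of the $i$-th ring, and $Q(f_i,f_i)$ is only of order $1/k$. The entry $W_{ij}$ is a sum over paths from ring $i$ to ring $j$, and it is of the same order in $n$. The third moment shows that $W$ has many large positive eigenvalues.

Besides \cite{K,SS}, we use several known ideas: the diagrams of non-backtracking paths of \cite{FS}, the centring of permutation matrices and the cancellation on edges passed once \cite{B}, and the removal of paths with too many self-intersections, as in \cite{B,Ma}. The new difficulty is that a short excursion into a cusp can cross almost $n$ triangles, so that paths intersect a polynomial number of times. We undo the inessential intersections and count the remaining ones scale by scale, in the manner of power counting for Feynman graphs \cite{He}.

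\section{Paths and classes of equivalence}

\subsection{Paths, runs and weights}

A {\it dart} is one of the copies of a triangle together with one of its sides. A {\it step} is an ordered pair $(u,v)$ of darts lying above the two banks of the same edge of $X$. We put $\xi(u,v)=1$ if $u$ is glued to $v$, and $\xi(u,v)=0$ otherwise. Each triangle of a ring has one {\it root corner}, at the cusp of the ring. The opposite dart is called a {\it spoke}, and the other two are {\it ring darts}.

A {\it path} $p$ is a non-empty sequence of steps $(u_t,v_t)$ such that $u_1$ is a spoke and $v_t,u_{t+1}$ are different darts of one triangle. In that triangle the path makes a left or a right {\it turn} around a corner. A {\it run} is a maximal sequence of consecutive equal turns, and its length is the number of turns. Let $m(p)$ be the length of the last run, with $m(p)=1$ if there is no turn. A step between two opposite turns is a {\it key step}. We define
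$$
\Pi(p)=\prod_t\left(\xi(u_t,v_t)-\frac1n\,{\bf 1}\{(u_t,v_t)\hbox{ is a key step}\}\right),
\eqno(3.1)
$$
and denote by $\Pi'(p)$ the same product with the last factor replaced by $1/n$.

The projection of $p$ to $X$ is its {\it word}, which is given by an initial dart of $X$ and a sequence of turns. Lift the word to $\bH$, let $\varrho$ be the distance between the centres of its first and last triangles, and put $\om=e^{-\varrho/2}$.

\vs
{\bf Lemma 3.1.} {\it {\rm(a)} A single run of length $m$ has $\om\asymp1/m$. If a word $w$ is cut into $w'$ and $w''$, then $\om(w)\ge a\,\om(w')\om(w'')$. If the cut is between two runs, then also $\om(w)\le C\om(w')\om(w'')$. A word has at most $C(1+\log(1/\om))$ runs.

{\rm(b)} The sum of $\om^2$ over the words with $r\le\log(1/\om)<r+1$ is at most $C$. The sum over the words with $k\le\log(1/\om)\le2k$ and given first and last darts is at least $ak$.

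{\rm(c)} The sum of $\om^2$ over the words with $\log(1/\om)=O(R)$ and more than $n^{0.39}$ turns is $o(R)$.}

\subsection{Trial functions}

Put $M=\lfloor n^{0.95}\rfloor$ and $K=n^{0.96}$. A path is {\it admissible} if

\vs
(A1) it makes no turn around a root corner;

(A2) its runs other than the last have total length at most $K$;

(A3) at most $10^4$ of its runs other than the last turn in any one triangle.
\vs

\noindent Let $\theta(p)$ be the product of $(1-(m-1)/M)_+$ over the runs of $p$, where $m$ is the length of the run.

We write each cusp of $X$ as $\{y>1\}/(z\mapsto z+1)$. Let $Y$ be the function equal to $y$ in these regions and to $1$ elsewhere, lifted to all covers. On each triangle of $X$ choose a smooth partition of unity $(\varphi_e)$, indexed by the sides, with $\varphi_e=1$ on $e$. Near an ideal vertex we require these functions to depend on $x$ only, and the function of the opposite side to vanish. Then $|\nabla\varphi_e|\le CY$.

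The cylinder $Z_i=\bH/(z\mapsto z+b_i)$ covers $X$. Its triangles form a copy of ring $i$ with a binary tree below each spoke. Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On $Z_i$ put
$$
F_i=b_i^{-1/2}y^{1/2}h(\log y)\,\chi_M,\qquad h(t)=e^{-|t|/k}\chi(|t|/R),
\eqno(3.2)
$$
where $\chi_M=\chi(Y/M)$ for $y<1$ and $\chi_M=1$ for $y\ge1$.

Let $\hat Z_i$ be the fibre product of $Z_i$ and $X_n$ over $X$. A path from ring $i$ ends in a definite triangle of $\hat Z_i$: its spoke and word give a triangle of $Z_i$, and its last dart gives a triangle of $X_n$.

We assign numbers $\eta(e)$ to the sides of $\hat Z_i$. Above the ring of $Z_i$, put $\eta=1$ on the sides of the triangles of the diagonal copy of ring $i$, and $\eta=0$ on the other sides. If $e$ is the upper side of a triangle below the ring, put
$$
\eta(e)=\sum\theta(p)\Pi(p),
$$
where the sum runs over the admissible paths from ring $i$ that end in this triangle. The two rules agree on the spokes. Extend $\eta$ to each triangle as $\sum_e\eta(e)\varphi_e$. Then $f_i$ is defined as the sum of $\eta F_i$ over the fibres of $\hat Z_i\to X_n$. It is Lipschitz and compactly supported.

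From now on, all sums run over admissible paths with $\theta\ne0$ and $\log(1/\om)\le2R$. The symbol $\Pi^*$ stands for $\Pi$ or $\Pi'$, both being allowed in one sum, and the coefficients $\alpha$ are non-random.

A {\it simple sum} is a sum $\sum\alpha(p)\Pi^*(p)$ over paths from one given ring to a triangle of a given ring. A {\it double sum} is a sum $\sum\alpha(p,p')\Pi^*(p)\Pi^*(p')$ over paths $p$ from ring $i$ and $p'$ from ring $j$ that end in the same triangle of $X_n$. Here we allow $p'$ to be absent, with $\om(p')=\Pi^*(p')=1$, when $p$ ends on ring $j$.

Let $\CP_{ij}$ be the set of admissible paths from ring $i$ whose last step is one of the gluings of ring $j$, and that satisfy (A2) and (A3) with the last run included.

\vs
{\bf Lemma 3.2.} {\it There are functions $g_i$ such that
$$
Q(f_i,f_j)=\frac2k\,\delta_{ij}-\sum_{p\in\CP_{ij}}\kappa(p)\Pi(p)+\langle g_i,f_j\rangle+{\cal E}_{ij},
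\eqno(3.3)
$$
with the following properties.

{\rm(a)} $\kappa(p)=(b_ib_j)^{-1/2}\theta(p)\,h(2\log\om(p))\,\hat\om(p)$, where $\hat\om\asymp\om$ depends only on the word.

{\rm(b)} Each of $\|f_i\|^2$ and $e^{2A}k^4\|g_i\|^2$ is at most $CR$ plus a double sum over two paths from ring $i$, both present, with $|\alpha|\le Cb_i^{-1}\om(p)\om(p')\log(2m(p))$.

{\rm(c)} ${\cal E}_{ij}$ consists of a number $O(1/M)$, two simple sums with $\alpha=O(\om k^{-1}\log^2n)$, and five double sums with $|\alpha|\le C\om(p)\om(p')\log n$ that satisfy, respectively:

{\rm(E1)} the bound on $\alpha$ holds with the extra factor $m(p)/M$;

{\rm(E2)} $p$ appears with $\Pi'$;

{\rm(E3)} more than $10^4$ runs of $p$, including the last, turn in one triangle;

{\rm(E4)} $p$ ends on a ring and $p'$ is present;

{\rm(E5)} the bound on $\alpha$ holds with the extra factor $\exp(-n^{0.009})$.}

\subsection{Systems of paths and diagrams}

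The moments we need are sums over {\it systems} of at most six paths. Each path of a system either ends on a ring or is coupled with another path that ends in the same triangle, and there are at most two couples. The number $e_i$ of extremities of paths on ring $i$ is even for every $i$.

A key step is {\it isolated} if its darts are not ring darts and are used by no other step of the system. In $\E\prod\Pi^*(p)$, we expand the factors of all non-isolated key steps and call the resulting summands {\it terms}. In a term, each step is {\it real} (factor $\xi$), {\it fictitious} (factor $\pm1/n$) or isolated. We discard the terms with incompatible real steps.

\vs
{\bf Lemma 3.3.} {\it Given that all real steps are glued, the expectation of the product of the factors of $b$ isolated steps is at most $(n^{-0.01}/n)^b$ in absolute value.}
\vs

To a term we attach a graph $U$. Its vertices are the triangles of the rings and those visited by the paths. Its edges are the gluings of the rings, the distinct gluings used by real steps, and a separate edge for each fictitious or isolated step. The paths are non-backtracking walks in $U$. The {\it multiplicity} of an edge is the total number of passages through it.

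The {\it nodes} of $U$ are the vertices on the rings, the vertices of degree at least three, and the {\it special} vertices. The latter are the ends of the couples and, for each path that comes from (E3), one {\it marked} triangle with the property stated there. The nodes cut the part of $U$ outside the rings into {\it threads}.

All passages through a thread make the same turns at its inner vertices, up to reversal, so a thread has runs of its own. Its first and last runs are called its {\it parts}. If it has at least two runs, what lies between its parts is its {\it core}, which may be empty. A thread is {\it long} if it has at least two runs and multiplicity two.

In Subsection 6.1 we simplify $U$ by undoing certain crossings. The result, with the walks on it, is the {\it diagram} of the term. Let $s$ be its number of edges minus its number of vertices, let $E_2$ be its number of long threads, and put
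$$
d=3s-E_2.
$$
The {\it mass} of a set of terms is the sum of their absolute values, each multiplied by $\prod_p\om(p)\log(2m(p))$.

\vs
{\bf Lemma 3.4.} {\it Let $A\ge A_0(X)$.

{\rm(a)} Consider the systems of $q\le6$ paths that start and end on prescribed rings. Assume that either $q=2$ or every path has at least $\sqrt k$ runs. Apart from a set of mass $o(R^{-q})$, all terms have $d=q$ and only real steps. For $s_0\le5$, those of them with $s\ge s_0$ have mass at most
$$
C\gamma^{s_0}R^{-q}\prod_ib_i^{e_i/2}.
\eqno(3.4)
$$
If $q=2$, the systems in which some path has fewer than $\sqrt k$ runs or more than $n^{0.4}$ steps have mass $o(R^{-2})$.

{\rm(b)} The systems formed by one couple of paths from ring $i$ have mass at most $CRb_i$.

{\rm(c)} Each of the double sums {\rm(E1)--(E5)} has second moment $O(n^{-0.8})$.}

\section{Proof of main results}

Put $W_{ii}=0$. For $i\ne j$, let $W_{ij}$ be the sum of $\kappa(p)\Pi(p)$ over those $p\in\CP_{ij}$ that have at least $\sqrt k$ runs and at most $n^{0.4}$ steps.

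\subsection{Estimate of $Q+W$}

We use (3.3) and recall that $R$ and $k$ are of order $n^{1/3}$. Parts (a) and (c) of Lemma 3.4 give $\E{\cal E}_{ij}^2=o(R^{-2})$.

By Lemma 3.4(a) with $q=2$, the sum over $\CP_{ij}$ differs from $W_{ij}$ by $o(1/R)$ in $L^2(\P)$ when $i\ne j$. When $i=j$, its norm in $L^2(\P)$ is at most $C/R$. Note that the widths in (3.4) cancel with those in $\kappa$.

Lemmas 3.2(b) and 3.4(b) give $\E\|f_i\|^2\le CR$ and $\E\|g_i\|^2\le Ce^{-2A}k^{-4}R$. By the Cauchy--Schwarz inequality,
$$
\E\|Q+W\|_2\le\frac{C\sqrt N}{k}+\Big(\sum_i\E\|g_i\|^2\sum_j\E\|f_j\|^2\Big)^{1/2}+o(1/R)\le\frac{CA^2e^{-A}N}R .
$$

\subsection{Estimate of the moments of $W$}

We have $\|W\|_4^4=\sum W_{ij}W_{lj}W_{lm}W_{im}$. A connected component of a diagram that contains $r$ rings contributes at least $r-1$ to $s$. Hence $s\ge3$ when $i,j,l,m$ are distinct. We apply (3.4) with $s_0=3$ in this case and with $s_0=0$ otherwise, and obtain
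$$
\E\|W\|_4^4\le C(N^4\gamma^3+N^3)R^{-4}\le C\gamma^3(N/R)^4 .
$$
This proves (2.3).

For distinct $i,j,l$, put $T_{ijl}=W_{ij}W_{jl}W_{li}$. Lemma 7.1 below gives numbers $\tau_{ijl}$ such that
$$
aA^{-3}\gamma^2R^{-3}\le\tau_{ijl}\le C\gamma^2R^{-3},\qquad|\E T_{ijl}-\tau_{ijl}|\le C\gamma^3R^{-3},
\eqno(4.1)
$$
and, for disjoint triples,
$$
|\E T_{ijl}T_{i'j'l'}-\tau_{ijl}\tau_{i'j'l'}|\le C\gamma^5R^{-6}.
\eqno(4.2)
$$
Thus $|\E(T_{ijl}-\tau_{ijl})(T_{i'j'l'}-\tau_{i'j'l'})|\le C\gamma^5R^{-6}$ for disjoint triples. For the at most $9N^5$ other pairs of triples, (3.4) gives the bound $CR^{-6}$. Since $\Tr W^3=\sum T_{ijl}$, we get (2.4) with $\tau=\sum\tau_{ijl}$. Theorem 2.3 is proved. $\Box$

\subsection{Proof of Theorem 2.1 and Theorem 2.2}

We first keep the conditioning. Put $V=-RQ/(N\gamma)$ and $\tilde W=RW/(N\gamma)$. By Theorem 2.3 and Markov's inequality, with probability at least $1-C/A$,
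$$
\|V-\tilde W\|_2\le A^{23}e^{-A},\qquad\|\tilde W\|_4^4\le A/\gamma,\qquad\Tr\tilde W^3\ge aA^{-3}/\gamma .
$$
For large $A$, H\"older's inequality then gives $\|V\|_4^4\le2A/\gamma$ and $\Tr V^3\ge aA^{-3}/(2\gamma)$. The matrix $V$ is symmetric. If it has $J_+$ positive eigenvalues, then $\Tr V^3\le J_+^{1/4}\|V\|_4^3$. Therefore $J_+\ge aA^{-15}/\gamma=aA^5$.

The form $Q$ is thus negative definite on a space of dimension at least $aA^5$. By the minimax principle, $X_n$ has at least this many eigenvalues below
$$
\lambda=\frac14-A^{46/3}n^{-2/3}.
$$
The surface $X$ has finitely many eigenvalues below $1/4$. So, if $A$ is large in terms of $J$ and $x$, the complement $\cal B$ of the event in (2.1) has conditional probability at most $C/A$, whatever $L$ is.

We now remove the conditioning. Let $\nu$ be the number of all rings of $X_n$ with widths in $[3,L]$, and put $\Lambda=\sum_{b=3}^L1/b$. There are $(1+o(1))n^\ell/b$ possible rings of width $b$, where $\ell$ is their number of triangles. Each is present with probability $(1+o(1))n^{-\ell}$, and these probabilities multiply asymptotically for disjoint rings. Tuples of rings that are not disjoint have more gluings than triangles, so their expected number is $O(1/n)$.

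Hence the factorial moments of $\nu$ converge to those of the Poisson law of mean $\Lambda$, and these rings are disjoint with high probability. Let $S$ be the number of ordered $N$-tuples of disjoint rings among them. Then $\E S\to\Lambda^N$. If $L$ is large in terms of $A$, then $\limsup\P\{S<\Lambda^N/2\}\le1/A$. Consequently
$$
\limsup_{n\to\infty}\P({\cal B})\le\frac1A+\frac2{\Lambda^N}\limsup_{n\to\infty}\E(S{\bf 1}_{\cal B})\le\frac{1+2C}A .
$$
Letting $A\to\infty$ proves Theorem 2.1.

By Dixon's theorem \cite{D}, two independent uniform permutations generate a transitive group with probability tending to one. Each subgroup of index $n$ is the stabiliser of $1$ for exactly $(n-1)!$ transitive homomorphisms $\Gamma\to S_n$. Theorem 2.2 follows. $\Box$

\section{Auxiliary statements}

\subsection{Proof of Lemma 3.1}

Send the cusp around which a run turns to infinity. The two centres are then at comparable heights and at horizontal distance $\asymp m$, so $\om\asymp1/m$. The lower bound in (a) is the triangle inequality.

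The sides crossed just before and just after a key step have no common ideal vertex, and there are finitely many such configurations up to isometry. A geodesic that crosses both sides therefore passes within distance $C$ of the centres at the key step, and has length at least $a$ between these sides. This proves the rest of (a).

The number of centres within distance $\varrho$ of a given one is $\asymp e^\varrho$, by the lattice point theorem for groups of finite covolume \cite{LP}. This gives (b) without the condition on the darts. In a connected cubic graph, any two directed edges are joined by a non-backtracking walk. Adding such walks of bounded length at both ends of the words imposes the condition.

For (c), put $T=n^{0.39}$ and bound the indicator of having more than $T$ turns by $T^{-1}\sum_{\rm runs}\min(m,T)$. Cut the word before and after the chosen run. By (a) and (b), the sum is $O(R^2T^{-1}\sum_m\min(m,T)m^{-2})=o(R)$. $\Box$

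\subsection{Proof of Lemma 3.2}

On the triangle of $Z_i$ reached by $p$, we have
$$
y^{1/2}\le C\om(p)\,\frac{m\sqrt Y}{m+Y},\qquad m=m(p).
\eqno(5.1)
$$
Here $m$ can be replaced by $1$ away from the ideal vertex around which the last run turns. Indeed, in the coordinates $(x,Y)$ of an ideal vertex, $y$ is a constant multiple of $Y/((x-x_0)^2+Y^2)$. On our triangle $|x-x_0|\le Cm$ for the vertex of the last run, and $|x-x_0|\le C$ for the other two. At the centre, $y\asymp\om(p)^2$.

Both $F_i$ and $|\nabla F_i|$ are at most $Cb_i^{-1/2}y^{1/2}$, and below the ring they vanish for $Y>2M$. By (5.1), paths with $\log(1/\om)>2R$ do not contribute.

Consider a triangle of $\hat Z_i$ below the ring, with upper side $e_0$. For a lower side $e$, let $pe$ denote $p$ continued through $e$. By (3.1), a path $p$ ending in this triangle contributes to $\eta(e)-\eta(e_0)$ the amount
$$
\begin{cases}
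O(1/M)\,\Pi(p)&\text{if $pe$ does not change the direction of turning,}\\
-\theta(p)\Pi'(p)&\text{if it changes it and is admissible,}\\
-\theta(p)\Pi(p)&\text{if it changes it and is not admissible.}
\end{cases}
\eqno(5.2)
$$
In the first case $pe$ is admissible whenever $\Pi(p)\ne0$. This is because a run stays around one cusp of $X_n$, and a spoke cannot be glued to a ring dart. In the other two cases, (5.1) holds with $m=1$ on the support of $\varphi_e$.

Now $\eta=\eta(e_0)+\sum_e(\eta(e)-\eta(e_0))\varphi_e$. Hence, on a triangle of $X_n$,
$$
f_j=F_j{\bf 1}_{{\rm ring}\,j}+\sum_{p'}\Pi^*(p')u_{p'},\qquad|u_{p'}|+|\nabla u_{p'}|\le C\om(p')\sqrt Y .
\eqno(5.3)
$$
The sum runs over the paths from ring $j$ that end in this triangle. The functions $u_{p'}$ are non-random, and $b_j^{1/2}|u_{p'}|$ also obeys the bound (5.1).

Green's formula on $\hat Z_i$, with $\Delta\ge0$ and $f_j$ lifted, gives
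$$
Q(f_i,f_j)=\int\eta f_j\,(\Delta-\lambda)F_i+\int\nabla\eta\cdot(F_i\nabla f_j-f_j\nabla F_i).
\eqno(5.4)
$$
Since $(\Delta-\lambda)(y^{1/2}h)=y^{1/2}(k^{-2}h-h'')$, we have
$$
(\Delta-\lambda)F_i=b_i^{-1/2}y^{1/2}\left(\frac2k\,\delta_0(\log y)+h_1(\log y)\chi_M+O(1)\,{\bf 1}\{y<1,\ M\le Y\le2M\}\right),
\eqno(5.5)
$$
where $|h_1|\le Ce^{-A}k^{-2}$ and $h_1$ vanishes outside $[-2R,2R]$.

Define $g_i$ in the same way as $f_i$, with $h_1$ in place of $h$. The middle term of (5.5) then gives $\langle g_i,f_j\rangle$. The first summand in (5.3) has squared norm at most $CR$. Moreover
$$
\int_1^\infty\frac{m\sqrt Y}{m+Y}\,\frac{m'\sqrt Y}{m'+Y}\,\frac{dY}{Y^2}\le\log(1+m).
$$
This proves (b) for $f_i$, and in the same way for $g_i$.

The first term of (5.5), together with the part of its last term that lies on ring $i$, gives $2\delta_{ij}/k+O(1/M)$ and a simple sum with $\alpha=O(\om/k)$. The rest of the last term gives a double sum of type (E1), by (5.1) and (5.3).

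We turn to the second integral in (5.4). The first line of (5.2) gives coefficients bounded by
$$
\frac CM\,\om(p)\om(p')\int_1^{2M}Y\,\frac{m\sqrt Y}{m+Y}\,\sqrt Y\,\frac{dY}{Y^2}\le\frac{Cm}M\,\om(p)\om(p')\log n .
$$
This is again of type (E1). The same integral with $m=1$ bounds the coefficients from the other two lines by $C\om(p)\om(p')\log n$.

The second line of (5.2) gives (E2). In the third line, a failure of (A3) gives (E3). A failure of (A2) gives (E5), since then $\theta(p)\le\exp(-K/(2M))$. If only (A1) fails, then $\Pi(p)=0$ unless the last step of $p$ is a gluing of a ring. When $p'$ is present, we get (E4). When it is absent, $p\in\CP_{ij}$, and $\Pi(p)$ has the coefficient
$$
-\theta(p)\int\nabla\varphi_e\cdot(F_i\nabla F_j-F_j\nabla F_i),
\eqno(5.6)
$$
where the integral is over one triangle of ring $j$.

Use the coordinates $(x,y)$ of $Z_j$, reflected if necessary, so that $e_0$ and $e$ lie on the lines $x=x_1$ and $x=x_2>x_1$. The square root of the height of $Z_i$ becomes
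$$
G=\hat\om\,\big(y/((x-x_0)^2+y^2)\big)^{1/2}.
$$
The path enters the preceding triangle through its spoke, so $x_1-1\le x_0\le x_1$ and $\hat\om\asymp\om(p)$.

In (5.6), replace $F_i$ by $b_i^{-1/2}h(2\log\om(p))G$ and $F_j$ by $b_j^{-1/2}y^{1/2}$. Freezing the two factors $h$ costs $O(\om k^{-1}\log^2n)$. Removing the factors $\chi_M$ costs $O(\om/M)$, because $\varphi_e$ does not depend on $Y$ in the cusps. The vector field $G\nabla y^{1/2}-y^{1/2}\nabla G$ is divergence-free and has no flux at the ideal vertices. Its integral against $\nabla\varphi_e$ is therefore its flux through $e$, which is
$$
\int_0^\infty\frac{\hat\om\,y\,(x_2-x_0)}{((x_2-x_0)^2+y^2)^{3/2}}\,dy=\hat\om .
$$
This proves (a), and the errors form the second simple sum. $\Box$

\subsection{Proof of Lemma 3.3}

Different edges of $X$ are independent, so we may assume that all $b$ steps lie above one edge. A system has at most $CK$ steps, and $b\le CR$. After conditioning, the permutation of this edge is uniform on $n'$ points, with $0\le n-n'\le CK$. Any $j$ of the isolated steps are glued with probability $(n'-j)!/n'!=\E\zeta^{-j}$, where $\zeta$ has the Gamma distribution of parameter $n'+1$. The expectation in question therefore equals $\E(1/\zeta-1/n)^b$. Its absolute value is at most
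$$
n^{-b}\left(\E(\zeta-n)^{2b}\ \E\zeta^{-2b}\right)^{1/2}\le n^{-b}\left(C(K+\sqrt{bn})/n\right)^b\le(n^{-0.01}/n)^b.\qquad\Box
$$

\section{Diagrams and islands}

In this section we prove Lemma 3.4.

\subsection{Islands and the reduction procedure}

In each long thread, choose an edge that separates two of its runs, and call it a {\it link}. Both passages through a link are key steps.

Let $P$ be any set of parts of length at least two, and let $\CR(P)$ be the set of runs of the paths that contain a part from $P$. We modify $U$ as follows. In each part from $P$, delete one edge that joins two of its vertices. For each run in $\CR(P)$, add a new edge from the vertex of its first turn to that of its last turn, and {\it reroute} the path through it. The rerouted paths are non-backtracking, and they use each new edge once.

The connected components that remain when the links are also removed are called {\it islands}. For an island $I$, let $g(I)$ be its first Betti number and let $l(I)$ be the number of ends of links on it. Computing the Euler characteristic, we get
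$$
D(P):=d-3\big(|P|-|\CR(P)|\big)=\sum_I\delta(I),\qquad\delta(I)=3g(I)+l(I)-3 .
\eqno(6.1)
$$

We call an island {\it cyclic} if it is visited by a rerouted path and is neither a tree nor a single ring with trees attached. Contract each ring to a point. The multiplicities of the rerouted paths then have an even sum at each vertex, so every edge of odd multiplicity lies on a cycle of such edges. Links have multiplicity two. Hence
$$
\hbox{\it every edge of odd multiplicity outside the rings lies in a cyclic island.}
\eqno(6.2)
$$
In particular, this holds for the new edges.

Suppose that, for some $P$, an island $I$ is a tree without special vertices and $l(I)\le2$. By (6.2), no run of $\CR(P)$ starts or ends in $I$. It follows that $I$ contains a node.

An original path that enters $I$ through a deleted edge stays in one run, and so leaves through a deleted edge. Its route is determined by the edge of entry, because a dart at a node carries at most one real edge. All other passages through $I$ go from one end of a link to another. Hence either $l(I)=0$, or $l(I)=2$ and there are exactly two such passages, along the same route.

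We then replace $I$ by disjoint copies of these routes. This decreases the number of nodes. We repeat the operation, by some fixed rule, for as long as it is possible. The result is the diagram of the term, which we still denote by $U$. It maps onto the original graph and has the following properties.

\vs
(D1) For every $P$, each island without special vertices has $\delta(I)\ge0$.

(D2) An edge adjacent to a node is the only edge of $U$ above its image.

(D3) A key step of multiplicity one that is not adjacent to a node is isolated.
\vs

\noindent Properties (D2) and (D3) hold in the original graph. The operation preserves them, because it duplicates only edges of $I$, leaves no node on the copies, and puts the key steps of $I$ on a route of multiplicity two.

For the rest of the section we record the values of $\delta$. An island that contains a ring has $\delta\ge l$. A cyclic island has $\delta\ge3$ if it contains a ring. Otherwise it is entered through a link, and $\delta\ge1$. There are at most four special vertices, so $D(P)\ge-12$ in all cases.

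\subsection{Sum over diagrams}

Let $E$ be the number of threads and let $\rho$ be the number of their ends on the rings. Then $s$ equals $E$ minus the number of nodes off the rings. Summing the degrees of these nodes, we find
$$
d=(E-E_2)+\rho+\sum_v(\deg v-3).
\eqno(6.3)
$$
Only special vertices give negative summands, and these total at least $-6$. Thus $d\ge-6$ and $E\le3s+6$.

A node is {\it regular} if it is off the rings, is not special, has degree three, and all its threads are long. A part is regular if it is adjacent to a regular node. By (6.3), at most $6(d+8)$ ends of threads lie at irregular nodes. In particular,
$$
\hbox{\it there are at most $6(d+8)$ irregular parts.}
\eqno(6.4)
$$
We now bound the mass of the terms with given $s$ and $d$, by summing over the data that determine a term.

\vs
{\it Routes.} We say that a run {\it winds} if it passes twice through the same corner of a node. Such a run goes periodically around a cycle. We record its number of full rounds separately. The remaining number of passages through nodes is at most $C(s+1)$, by (A3). Likewise, at most $C(d+8)$ runs wind.

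Follow the paths one after another. At each passage through a node, record the darts and the edges used. When a thread is used for the first time, record the directions of its parts, whether it has a core, the kinds of its two extreme steps, and whether it leads to a new node off the rings. It fails to do so $s$ times, and then we name the node. The kinds of all other steps are determined, by (D3). Including the choice of marked nodes, there are at most $C^{s+1}(s+1)^sB$ possibilities. Here $B\le(CNL)^\rho$ counts the positions of the ends of threads on the rings.

\vs
{\it Labels.} Fix the words of all threads, and sum over the triangles of $X_n$ assigned to the vertices of $U$. Remove $s$ edges adjacent to nodes so that only trees attached to the rings remain. Explore these trees. Real steps are followed by revealing the gluings, and the other steps by choosing their endpoints uniformly. These choices have total weight one.

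By (D2), each removed real edge must be a gluing not yet revealed. Its conditional probability is at most $1/(n-CK)$. Every other removed edge has weight $1/n$. With Lemma 3.3, the sum of the absolute values of the terms is at most
$$
(n-CK)^{-s}\,n^{-0.01b},
\eqno(6.5)
$$
where $b$ is the number of isolated steps.

\vs
{\it Cores.} By Lemma 3.1(a), $\prod_p\om(p)$ is at most $C^{s+1}$ times the following product. Each core $w$ of multiplicity $\mu$ gives a factor $\om(w)^\mu$. Each run of a path outside the cores gives a factor $1/m$, where $m$ is its length.

For $\mu\ge3$, the sum over $w$ is bounded by Lemma 3.1(b). For $\mu=1$, we use (D3) and (6.5), and the sum is at most $C\sum_j(Cn^{-0.01}\log n)^j\le C$. In both cases, the cores with at least $j$ runs contribute at most $Ce^{-aj}$.

The cores of the long threads satisfy $\sum\log(1/\om(w))\le C(R+s)$, and $E_2\le CR$. By Lemma 3.1(b), their total contribution is at most $C^{s+1}R^{E_2}/E_2!$.

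\vs
{\it Regular parts.} The three passages through a regular node use its three corners. So each adjacent part is by itself a run of one passage. It also lies in a run of another passage, and that run contains at most two parts, both adjacent to this node. The sum over the three lengths is therefore at most $(\sum m^{-3/2})^3$.

\vs
We have $n^{-s}R^{E_2}=\gamma^sR^{-d}$. Moreover $(s+1)^s/E_2!\le C^{s+1}(d_++1)^{d_+/3}$, because $E_2<s$ implies $s\le d$ and $s-E_2\le d/3$. The mass is thus at most
$$
C(C\gamma)^sR^{-d}(d_++1)^{d_+/3}\,B\,\Sigma .
\eqno(6.6)
$$
Here $\Sigma$ bounds, for a fixed route, the sum over the lengths of the irregular parts and over the numbers of rounds. It includes the factors $\log(2m(p))$.

\vs
{\it Irregular parts.} The sum over the number of rounds of a winding run costs $C\log n$. After that, each run contributes the inverse length of its longest part, or $1$ if it contains no part. Fix the dyadic interval that contains the length of each irregular part, and let $P_t$ be the set of irregular parts of length at least $2^t$. The sum over the lengths in these intervals is at most
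$$
\prod_{1\le t\le\log_2M}2^{|P_t|-|\CR(P_t)|}=\prod_{1\le t\le\log_2M}2^{(d-D(P_t))/3}.
\eqno(6.7)
$$
The choice of the intervals, the rounds and the logarithms together cost at most $(\log n)^{C(d+8)}$.

Consider now a class of terms such that $D(P_t)\ge d_*$ for all $t$, where $d_*$ is a fixed integer. Suppose first that $d'=d-d_*>0$. The exponent in (6.7) is at most $d'/3$, and it is also at most $|P_t|\le CK2^{-t}$. Hence (6.7) is at most $(CK/d')^{d'/3}$. The power of $d'$ cancels the power of $d_++1$ in (6.6), up to $C^{d'}$. Also $K^{1/3}/R=O(n^{-1/75})$. For small $\gamma$ we can sum over $s$, and the mass of the terms with given $d$ is at most
$$
R^{-d_*}n^{-(d-d_*)/100}\qquad(d>d_*).
\eqno(6.8)
$$
If $d\le d_*$, then (6.7) is at most $CM^{(d-d_*)/3}$, and the mass is at most
$$
R^{-d_*}(n/M)^{(d_*-d)/3}\,n^{o(1)}\qquad(d\le d_*).
\eqno(6.9)
$$

\subsection{Proof of Lemma 3.4}

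{\it Part} (a). Suppose first that every path uses a link. Each of the $2q$ extremities is joined, within its island, to the nearest passage of its path through a link. Each end of a link carries two passages. So the values of $l$ on the islands with rings add up to at least $q$. Therefore
$$
D(P)\ge q,\qquad\hbox{and}\quad D(P)\ge q+1\ \hbox{ if there is a cyclic island.}
\eqno(6.10)
$$
In particular $d=D(\emptyset)\ge q$, and the terms with $d>q$ have mass $o(R^{-q})$ by (6.8).

Let $d=q$. Then no island is cyclic for $P=\emptyset$. Hence no run winds, by (A1), and all steps are real, by (6.2). The island of ring $i$ has $l=e_i/2$. It follows that at most $e_i/2$ ends of threads lie on this ring, and $B\le C\prod b_i^{e_i/2}$.

If $P_t\ne\emptyset$, then there is a new edge, hence a cyclic island. The corresponding factor of (6.7) is then at most $2^{-1/3}$. The number of irregular parts is bounded. Summing over the largest dyadic scale $T$, we get
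$$
\Sigma\le C\sum_{T\ge0}(T+1)^C2^{-T/3}\le C .
$$
Now (6.6) gives (3.4).

Next suppose that some path uses no link. Its island contains a ring and is cyclic, so $D(P)\ge3$ for all $P$. For $q=2$, such terms are negligible by (6.8). For $q>2$, this path has at least $\sqrt k$ runs. It has at most $C(d+8)$ runs outside the cores and passes through at most $C(d+8)$ cores, none of multiplicity two. So either $d\ge k^{1/4}$, or one of these cores has at least $ak^{1/4}$ runs. By (6.8), (6.9) and the estimate for cores, these terms have mass smaller than any power of $1/n$.

It remains to prove the last assertion of (a). By dominated convergence we may take $d=2$ and fix $s$. A path with fewer than $\sqrt k$ runs passes through a long thread whose core has $\log(1/\om)\le C\sqrt k\log n$. This replaces one factor $R$ by $o(R)$. A path with more than $n^{0.4}$ steps contains a part or a core with more than $n^{0.39}$ turns. For the core of a long thread, we apply Lemma 3.1(c). In the other cases, we get the tail of one of the convergent series above.

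\vs
{\it Part} (b). Let $I$ be the island that contains the end of the couple. If $I$ is cyclic or contains a ring, then $D(P)\ge0$. Otherwise $\delta(I)\ge-2$, the island of ring $i$ has $\delta\ge1$, and any cyclic island adds at least one more. So (6.10) holds with $-1$ in place of $q$. If $d=-1$, exactly one end of a thread lies on a ring, and $B\le Cb_i$. The argument of part (a) gives the bound $CRb_i$.

\vs
{\it Part} (c). The second moment is a sum over systems made of two pairs $(p,p')$ of the same type. For (E5), it suffices to use (6.8) and (6.9) with $d_*=-12$. For (E4), the system consists of four paths between rings. Then $D(P)\ge3$ by the proof of (a), and the mass is $R^{-3}n^{o(1)}$.

For the other types, we call an island {\it heavy} if it is cyclic or has $l\ge6$. We claim that
$$
D(P)\ge3\quad\hbox{\it if the marked vertices and the ends of both paths $p$ lie in heavy islands.}
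\eqno(6.11)
$$
Indeed, all $\delta(I)$ are then non-negative. A heavy island that contains a ring has $\delta\ge3$. If there is no such island, both paths $p'$ are present, and all four paths leave the islands of their rings. These islands contribute at least $2$ to (6.1), and a heavy island contributes at least $1$.

For (E2), the last step of $p$ is fictitious and has multiplicity one. So (6.2) and (6.11) apply, and the mass is $R^{-3}n^{o(1)}$.

Consider (E1). If the last run of $p$ winds or belongs to $\CR(P)$, then $p$ ends in a cyclic island. When it winds, we drop the factor $m(p)/M\le1$. When it does not wind, this factor changes its contribution from $1/m(p)$ to $1/M$. We may then count it in $\CR(P_t)$ for every $t$ in (6.7). If it was not there already, this amounts to adding one edge, possibly a loop, inside the island where $p$ ends. The same applies to a path without turns.

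Thus (6.1) and (6.11) give $D(P_t)\ge3$ for the modified exponents. By (6.8), (6.9) and $d\ge-6$, the second moment is at most $R^{-3}(n/M)^3n^{o(1)}=O(n^{-0.8})$.

Finally, consider (E3). The terms with $d>500$ have mass $O(1/n)$, by (6.8) with $d_*=-12$. Let $d\le500$, and let $P$ consist of irregular parts. If $|\CR(P)|\ge5000$, then (6.4) gives
$$
D(P)\ge d-18(d+8)+15000\ge3 .
$$
Otherwise the rerouted paths visit each marked vertex more than $5000$ times. In an island that is not cyclic, (A1) shows that one passage through the island visits a vertex at most twice. There are at most $l+4$ such passages. So the marked vertices lie in heavy islands.

The end of $p$ lies in a cyclic island if the last run of $p$ belongs to $\CR(P)$. Otherwise it lies in the island of the marked vertex. Hence (6.11) applies, and the mass is $R^{-3}n^{o(1)}$. Lemma 3.4 is proved. $\Box$

\section{Estimates from below}

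{\bf Lemma 7.1.} {\it There exist numbers $\tau_{ijl}$ that satisfy (4.1) and (4.2).}

\vs
{\it Proof.} The diagrams of $\E T_{ijl}$ connect three rings, so $s\ge2$. By Lemma 3.4(a), up to an error $C\gamma^3R^{-3}$ we may keep only the terms with $s=2$, $d=3$ and only real steps. These terms are non-negative. Since $\rho\ge3$, relation (6.3) shows that their diagram is a {\it tripod}: three long threads that join the three rings to one node.

A tripod is described by three words with at least two runs each. They start from spokes of the three rings and enter one triangle of $X$ through its three sides. We also specify the last step of each path, along its final ring. Put
$$
\tau_{ijl}=n^{-2}\sum\kappa(p_{ij})\kappa(p_{jl})\kappa(p_{li}),
$$
where the sum runs over the tripods whose three paths have at least $\sqrt k$ runs and at most $n^{0.4}$ steps.

For a given tripod, the sum over labels is at most $(1+o(1))n^{-2}$ by (6.5). In the exploration used there, the $O(n^{0.4})$ triangles met are distinct and off the rings with probability $1-O(n^{-0.2})$. The two remaining gluings then have probability at least $n^{-2}$. The paths so obtained belong to $\CP_{ij}$, $\CP_{jl}$ and $\CP_{li}$, and the reduction does not change their graph. Hence the tripods contribute $(1+o(1))\tau_{ijl}$. Together with (3.4), this gives both upper bounds in (4.1).

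For two disjoint triples, $s\ge4$. By (6.3), the diagrams with $s=4$ and $d=6$ are disjoint unions of two tripods. The same exploration shows that they contribute $(1+o(1))\tau_{ijl}\tau_{i'j'l'}$. Then (4.2) follows from (3.4) with $s_0=5$.

To bound $\tau_{ijl}$ from below, we keep only the triples of words $w_i,w_j,w_l$ with $k\le\log(1/\om)\le2k$ and at most $n^{0.39}$ turns each. By Lemma 3.1(a), each of them has at least $ak/\log n$ runs. For the corresponding paths, $\theta\ge1/2$ and $h(2\log\om)\ge e^{-9}$. Hence
$$
\kappa(p_{ij})\ge a(b_ib_j)^{-1/2}\om(w_i)\om(w_j).
$$
Ring $i$ has at least $b_i$ spokes. Parts (b) and (c) of Lemma 3.1 now give
$$
\tau_{ijl}\ge an^{-2}k^3=aA^{-3}\gamma^2R^{-3}.\qquad\Box
$$

\section{Discussion}

We have shown that the number of exceptional eigenvalues of a random cover of a surface with cusps tends to infinity in probability. The mechanism is that every cusp carries the solution $y^{1/2}$ of $\Delta f=f/4$, which can be cut off at distance $k$ at a cost of order $1/k$. A short cycle in a regular graph carries no such solution. Our argument says nothing against the Tracy--Widom conjecture for closed surfaces.

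In the language of random matrices, each cusp behaves like a perturbation of rank one at the critical point of the Baik--Ben Arous--P\'ech\'e transition \cite{BBP}. Our proof uses a large but bounded number of cusps, while a random cover of $\Gamma(2)\backslash\bH$ has about $3\log n$ of them. We therefore conjecture that the number of exceptional eigenvalues is of order $\log n$, and that $1/4-\lambda_1^{\rm new}$ is of order $(\log n/n)^{2/3}$. Neither statement is proved here.

Finally, Theorem 2.2 does not exclude covers of large degree without exceptional eigenvalues. It shows that they are rare, so that Selberg's conjecture describes a property that a typical subgroup does not have.

\end{document}
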